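\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\param}{\mathbf{c}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Lap}{\Delta}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eqpot}{\check{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\operatorname{loc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Universality of boundary confinements]{On universality of boundary confinements for the Coulomb gas}
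\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scale of boundary confinements for the planar determinantal Coulomb gas introduced by Ameur, Kang and Seo. We prove that their point fields appear at every regular boundary point, for every $C^2$-smooth potential with positive Laplacian at that point, and for every confinement from the ultraweak edge to the hard edge. No symmetry or analyticity is needed, and the rest of the droplet is arbitrary. The same theorem gives the scaling limits near cusps and double points, confirming a conjecture of Ameur, Kang, Makarov and Wennman. For finite confinement we also find the sharp modulus of continuity required of the potential away from the point, and we prove a Gumbel law for the largest distance from a particle to the droplet, without radial symmetry.
\end{abstract}

\maketitle

\section{Introduction and main results}

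The particles of a planar Coulomb gas condense on a compact set, the droplet, and their statistics near its boundary depend on how firmly they are kept from leaving it. Ameur, Kang and Seo \cite{AKS} quantified this by a confinement parameter $\param$. The value $\param=1$ is the free boundary, $\param=\infty$ is a hard edge along the boundary of the droplet, and $\param\to0$ is the ultraweak edge. For radially symmetric potentials and $0<\param<\infty$, they showed that the boundary scaling limit is the determinantal point field with $1$-point function
\begin{equation}\label{Rc}
R^{(\param)}(z)=\frac{e^{2(1-\param)(\re z)_+^2}}{\sqrt{2\pi}}\int_{-\infty}^0\frac{e^{-(2\re z-t)^2/2}}{\Phi_\param(t)}\,dt,
\end{equation}
where, with $\varphi(t)=\frac12\operatorname{erfc}(t/\sqrt2)$,
$$\Phi_\param(t)=\varphi(t)+\param^{-1/2}\big(1-\varphi(t/\sqrt\param)\big)e^{(1-\param)t^2/(2\param)}.$$
For other potentials their result is conditional on an approximate orthogonality relation, and they left universality as an open question.

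More is known for two values of the parameter. Hedenmalm and Wennman \cite{HW} proved universality for $\param=1$ when the outer boundary is a single analytic Jordan curve near which the potential is real-analytic. Cronvall and Wennman \cite{CW} treated $\param=1$ and $\param=\infty$ for droplets with several components. They assume that the potential is real-analytic and strictly subharmonic near the droplet, that the whole boundary consists of analytic Jordan curves, and that the potential meets its obstacle function only on the droplet.

In this note we prove universality for all $\param\in[0,\infty]$ and remove these global and analytic hypotheses. What matters is only the microscopic shape of the droplet at the point under study.

\subsection{Basic setup}
We use the conventions $\Lap=\partial\dbar$ and $dA=dxdy/\pi$. The potential $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, finite on some open set, and satisfies $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$. The equilibrium measure $\sigma$ is the probability measure minimizing
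$$\iint\log\frac1{|\zeta-\eta|}\,d\sigma(\zeta)d\sigma(\eta)+\int Q\,d\sigma.$$
Its support $S$, which is compact, is the \textit{droplet}. We always assume that $Q$ is finite and continuous near $S$. For a suitable constant $\gamma$, the \textit{obstacle function}
$$\eqpot(\zeta)=\gamma+\int\log|\zeta-\eta|^2\,d\sigma(\eta)$$
is then continuous on $\C$, and the difference
$$u=Q-\eqpot$$
vanishes on $S$ and is nonnegative almost everywhere, in particular wherever $Q$ is continuous. See \cite[Theorems I.1.3 and II.3.5]{ST}.

For $0\le\param<\infty$ put $Q^{(\param)}=\eqpot+\param u$. Let $Q^{(\infty)}$ equal $Q$ on $S$ and $+\infty$ elsewhere. We consider random configurations $\{\zeta_j\}_1^n$ with density proportional to
$$\prod_{j<k}|\zeta_j-\zeta_k|^2\prod_je^{-nQ^{(\param)}(\zeta_j)}.$$
For $\param=0$ this density is not integrable, and we use $n-1$ particles in the same field $n\eqpot$. In all cases the process is determinantal. Its correlation kernel $\bfK_n$ is the reproducing kernel for the space of those $qe^{-nQ^{(\param)}/2}\in L^2(dA)$ for which $q$ is a polynomial of degree at most $n-1$. We write $\bfR_n(\zeta)=\bfK_n(\zeta,\zeta)$.

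A point $p\in\partial S$ is \textit{regular} if, near $p$, the droplet is the closed region on one side of a $C^1$ arc.

\subsection{Scaling limit}
Let $p\in S$ be a point near which $Q$ is $C^2$-smooth, with $\Lap Q(p)>0$. Take points $p_n\to p$ and unit complex numbers $\nu_n$, and rescale by
\begin{equation}\label{resc}
\zeta=p_n+\nu_nr_nz,\qquad r_n=(n\Lap Q(p_n))^{-1/2}.
\end{equation}
Let $S_n$ be the image of $S$ in the $z$-plane. The rescaled process has kernel $K_n(z,w)=r_n^2\bfK_n(\zeta,\eta)$, where $\eta$ corresponds to $w$, and $1$-point function $R_n(z)=K_n(z,z)$. The confinement parameter $\param_n$ may depend on $n$.

To describe the limits, take an interval $I=(a_-,a_+)$ with $-\infty\le a_-<a_+\le\infty$, and put
$$\Omega_I=\{\re z\in I\},\qquad u_I(z)=2\dist(\re z,I)^2.$$
Let $\lambda=e^{(1-\param)u_I}$ if $\param<\infty$, and $\lambda=\1_{\Omega_I}$ if $\param=\infty$. Define
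$$\Phi_{\param,I}(t)=\sqrt{\frac2\pi}\int_\R e^{-2(x-t/2)^2}\lambda(x)\,dx,\qquad t\in 2I=(2a_-,2a_+),$$
and, with the Ginibre kernel $G(z,w)=e^{z\bar w-|z|^2/2-|w|^2/2}$,
$$K_{\param,I}(z,w)=G(z,w)\sqrt{\frac{\lambda(z)\lambda(w)}{2\pi}}\int_{2I}\frac{e^{-(z+\bar w-t)^2/2}}{\Phi_{\param,I}(t)}\,dt.$$
For $I=(-\infty,0)$ and $0<\param<\infty$, a Gaussian integration gives $\Phi_{\param,I}=\Phi_\param$, so that $K_{\param,I}(z,z)=R^{(\param)}(z)$. For the same $I$, the values $\param=0$ and $\param=\infty$ give the ultraweak and hard edge fields of \cite{AKS}.

A \textit{cocycle} is a function $g(z)\overline{g(w)}$ with $g$ continuous and unimodular. Multiplying a kernel by a cocycle does not change the process.

\begin{thm}\label{main}
Let $Q$ be $C^2$-smooth in a neighborhood of $S$, and let $\param_n\to\param$ in $[0,\infty]$. Suppose that $\1_{S_n}\to\1_{\Omega_I}$ in $L^1_{\loc}(\C)$. Then there are cocycles $c_n$ such that
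$$c_nK_n\to K_{\param,I}.$$
If $\param<\infty$, the convergence is locally uniform on $\C^2$. If $\param=\infty$, it is locally bounded on $\C^2$ and locally uniform on $(\C\setminus\partial\Omega_I)^2$.
\end{thm}

By the standard argument in \cite[Lemma 1]{AKMW}, the rescaled processes then converge to the determinantal point field with kernel $K_{\param,I}$. At a fixed boundary point we obtain the following alternative.

\begin{cor}\label{fixed}
Let $Q$ be $C^2$-smooth near $S$, and let $\param_n\to\param\in[0,\infty]$. Take $p_n=p\in\partial S$ with $\Lap Q(p)>0$.
\begin{enumerate}
\item[(i)] If $p$ is regular and $\nu_n$ is the outward normal at $p$, then the conclusion of Theorem \ref{main} holds with $I=(-\infty,0)$.
\item[(ii)] If $p$ is not regular, $Q$ is $C^{2,\alpha}$-smooth near $p$ for some $\alpha>0$, and $\param<\infty$, then $R_n\to0$ locally uniformly.
\end{enumerate}
\end{cor}

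In (i), the point may lie on any boundary component. The boundary may be singular elsewhere, $\Lap Q$ may vanish elsewhere, and $Q$ may meet $\eqpot$ outside $S$. The ultraweak field, constructed in \cite{AKS} as a limit of scaling limits, arises directly whenever $\param_n\to0$, at any rate.

\begin{rmk*}
Ameur, Kang, Makarov and Wennman \cite{AKMW} proved (ii) for real-analytic $Q$ and $\param=1$. They also rescaled about a point $p_n\in S$ which approaches a cusp or a double point while keeping microscopic distance $T$ from $\partial S$. As they observed, $S_n$ then tends to the strip $|\re z|<T$. They conjectured \cite[Section 1]{AKMW} that
$$R_n(z)\to\frac1{\sqrt{2\pi}}\int_{-2T}^{2T}e^{-(2\re z-t)^2/2}\,dt.$$
Theorem \ref{main} with $\param=1$ and $I=(-T,T)$ proves this for every $T>0$. For the related setting of almost Hermitian ensembles, where the potential varies with $n$, see \cite{A26}.
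\end{rmk*}

One may ask whether anything at all is needed of $Q$ away from $p$. Something is, and we can locate the threshold.

\begin{thm}\label{local}
Let $p\in\partial S$ be a regular point near which $Q$ is $C^{2,\alpha}$-smooth, with $\Lap Q(p)>0$, and let $\param_n\to\param<\infty$. Let $\omega$ be the modulus of continuity of $Q$ on a neighborhood of $S$. If
$$\omega(t)=o\big(1/\log(1/t)\big),\qquad t\to0,$$
then the conclusion of Corollary \ref{fixed}(i) holds. The statement becomes false if $o$ is replaced by $O$, even for $\param_n=1$ and a radial potential which is real-analytic near $p$.
\end{thm}

\subsection{Distribution of the maximal distance}
Fix $0<\param<\infty$ and a nonempty union $U$ of components of $\C\setminus S$. Write $\Gamma=\partial U$ and $d(\zeta)=\dist(\zeta,S)$. Let $d_n$ be the largest value of $d(\zeta_j)$ among the particles in $U$, or $0$ if there are none.

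Under the hypotheses below, $\Gamma$ is a finite union of smooth curves and $\kappa=\min_\Gamma\Lap Q$ is positive. With $ds=|d\zeta|/2\pi$, define $t_n$ by
\begin{equation}\label{tn}
\int_\Gamma e^{-t_n\Lap Q/\kappa}\,ds=\sqrt{\frac{2\pi}{n\kappa}}\;\Phi_\param(0)\log n.
\end{equation}
The logarithm of the left side is $-t_n(1+o(1))$, so $t_n\sim\frac12\log n$.

\begin{thm}\label{gumbel}
Let $Q$ be $C^2$-smooth near $S$, and $C^{2,\alpha}$-smooth with $\Lap Q>0$ near $\Gamma$. Suppose that all points of $\Gamma$ are regular and that $Q>\eqpot$ in $U$. Then for each $y\in\R$, the number of particles $\zeta_j\in U$ with
$$2\param n\kappa\,d(\zeta_j)^2>t_n+y$$
converges in distribution to a Poisson variable of mean $e^{-y}$. In particular,
$$\lim_{n\to\infty}\Prob\big(2\param n\kappa\,d_n^2-t_n\le y\big)=e^{-e^{-y}}.$$
\end{thm}

\begin{rmk*}
If $Q$ is radial and $U=\{|\zeta|>\rho\}$, then $2t_n$ is the constant $\gamma_n$ of \cite{AKS}, and we recover their theorem on the maximum modulus. For $\param=1$ the radial case goes back to Rider \cite{R} and to Chafa\"{\i} and P\'ech\'e \cite{CP}; see also \cite{MM}. For general potentials, Ameur \cite{A19} proved that the maximal distance is $O(\sqrt{\log n/n})$ with high probability, and a prediction of its size is discussed in \cite{BP}. For $\param=1$ and analytic data, exterior asymptotics for the kernel, related to Lemma \ref{tail} below, were obtained by Ameur and Cronvall \cite{AC}.
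\end{rmk*}

\subsection{Plan of this paper; sources of the method}
Section \ref{sec:prel} contains preliminaries. We bound the kernel on the diagonal from above in Section \ref{sec:up} and from below in Section \ref{sec:low}, where Theorem \ref{main} and Corollary \ref{fixed} are proved. Theorems \ref{local} and \ref{gumbel} are proved in Sections \ref{sec:rough} and \ref{sec:max}.

The scheme of matching two extremal bounds, with a Paley--Wiener argument for the upper one, is that of Cronvall and Wennman \cite{CW}. It builds on the compactness arguments of \cite{AKM}. We obtain both bounds by different means.

For the upper bound we use the classical Bochner--Kodaira identity, which here needs no information about $\partial S$. For the lower bound, \cite{CW} constructs peak functions along an entire boundary curve. We use instead a local cut-off and H\"ormander's estimate. The obstacle to doing so is that $\eqpot$ is harmonic outside $S$. We overcome it by taking one unit of Riesz mass from the droplet and spreading it over the plane, which changes the weight by a bounded amount. Devices of this kind occur in work on the dimension of Fock type spaces \cite{RS,BLY}.

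\subsection{Index of notation}
We write $z=x+iy$, $x_\pm=\max\{\pm x,0\}$ and $\|f\|_\psi^2=\int_\C|f|^2e^{-\psi}\,dA$. The disc with center $p$ and radius $r$ is $D(p;r)$, and $D_r=D(0;r)$. We fix a smooth function $0\le\chi\le1$, equal to $1$ on $D_1$ and compactly supported in $D_2$, and put $\chi_L(z)=\chi(z/L)$.

\section{Boundary universality: some preliminaries}\label{sec:prel}

In this section, smoothness of $Q$ is only used near $p$.

\subsection{The obstacle problem}
The first lemma is well known; cf.\ \cite{HM}.

\begin{lem}\label{obst}
On an open set where $Q$ is $C^2$-smooth, we have $d\sigma=\Lap Q\,\1_S\,dA$. On that set $u\in C^1\cap W^{2,2}_{\loc}$, and $\Lap u=\Lap Q\,\1_{S^c}=\Lap Q\,\1_{\{u>0\}}$ almost everywhere.
\end{lem}

\begin{proof}
Let $\zeta\in S$. By Jensen's formula, the mean of $\eqpot$ over $\partial D(\zeta;2t)$ exceeds $\eqpot(\zeta)$ by at least $\sigma(D(\zeta;t))\log4$. The excess is also $O(t^2)$, since $\eqpot\le Q$ with equality at $\zeta$. Thus $\sigma$ has locally bounded density, which gives the stated regularity. Consequently $\Lap u=0$ almost everywhere on $\{u=0\}\supset S$, while $\Lap u=\Lap Q$ off $S$.
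\end{proof}

If $p\in\partial S$ and $\Lap Q(p)>0$, then $u$ does not vanish identically near $p$, so $p$ is a free boundary point for this obstacle problem. We shall use Caffarelli's alternative \cite{C}, in the version for H\"older data due to Weiss and Monneau; see \cite{FGS}. It says that if $Q$ is $C^{2,\alpha}$-smooth near such a point, then exactly one of the following holds.
\begin{enumerate}
\item[(R)] The point $p$ is regular, and the boundary arc is $C^{1,\beta}$-smooth for some $\beta>0$.
\item[(S)] $u(p+\zeta)=P(\zeta)+o(|\zeta|^2)$, where $P\ge0$ is a homogeneous quadratic polynomial with $\Lap P=\Lap Q(p)$.
\end{enumerate}

\subsection{Rescaled weights}
Let $\zeta$ and $z$ be related by \eqref{resc}. By Taylor's formula and the identity $|z|^2=2x^2-\re z^2$, there are holomorphic polynomials $h_n$ of degree at most two such that
\begin{equation}\label{taylor}
nQ(\zeta)=2\re h_n(z)+2x^2+o(1)
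\end{equation}
locally uniformly in $z$. Put
$$u_n(z)=nu(\zeta),\quad \phi_n(z)=n\eqpot(\zeta)-2\re h_n(z),\quad W_n(z)=nQ^{(\param_n)}(\zeta)-2\re h_n(z).$$
The function $\phi_n$ is continuous and subharmonic on $\C$. We have $W_n\ge\phi_n$ almost everywhere, with equality on $S_n$.

Let $\calH_n$ be the space of entire functions
\begin{equation}\label{fq}
f(z)=r_nq(\zeta)e^{-h_n(z)},\qquad \deg q\le n-1,
\end{equation}
for which the norm $\|f\|_{W_n}=\|q\|_{nQ^{(\param_n)}}$ is finite. Its reproducing kernel $k_n$ satisfies
\begin{equation}\label{extr}
k_n(z,z)=\sup\{|f(z)|^2:\ f\in\calH_n,\ \|f\|_{W_n}\le1\}.
\end{equation}
Up to a cocycle, $K_n(z,w)$ equals $k_n(z,w)e^{-W_n(z)/2-W_n(w)/2}$.

Since $\eqpot=\log|\zeta|^2+O(1)$ at infinity, an entire function in $L^2(e^{-n\eqpot})$ is a polynomial of degree at most $n-2$. Hence
\begin{equation}\label{incl}
f\text{ entire},\ \|f\|_{\phi_n}<\infty\quad\Longrightarrow\quad f\in\calH_n,\ \|f\|_{W_n}\le\|f\|_{\phi_n}.
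\end{equation}

The limiting weights, which depend only on $x$, are given by
$$\phi=2x^2-u_I,\qquad e^{-W}=e^{-2x^2}\lambda.$$

\begin{lem}\label{weights}
Suppose that $\1_{S_n}\to\1_{\Omega_I}$ in $L^1_{\loc}$ and $\param_n\to\param$.
\begin{enumerate}
\item[(i)] $u_n\to u_I$ and $\phi_n\to\phi$ locally uniformly on $\C$.
\item[(ii)] Each open set $B\Subset\Omega_I$ lies in $S_n$ for large $n$, and then $\Lap\phi_n\ge\frac12$ on $B$.
\item[(iii)] $e^{-W_n}\to e^{-W}$ locally boundedly on $\C$, and locally uniformly off $\partial\Omega_I$. If $\param<\infty$, the convergence is locally uniform on $\C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix a disc $B\Subset\Omega_I$ and a large $R$ with $B\Subset D_R$. By Lemma \ref{obst}, $\Lap(u_n-u_I)\to0$ in $L^2(D_R)$. Therefore the potentials
$$g_n(z)=\int_{D_R}\log|z-w|^2\,\Lap(u_n-u_I)(w)\,dA(w)$$
tend to zero uniformly on $D_R$. The functions $H_n=u_n-u_I-g_n$ are harmonic in $D_R$. They are uniformly bounded below, since $u_n\ge0$, and they equal $-g_n$ on $B\cap S_n$. By Harnack's inequality they form a normal family. Each limit vanishes on $B$, because the area of $B\setminus S_n$ tends to zero, and so it vanishes identically. Thus $u_n\to u_I$, and \eqref{taylor} gives $\phi_n\to\phi$.

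(ii) Choose $\rho>0$ smaller than the distance from $B$ to $\partial\Omega_I$, and let $n$ be large. Suppose that $u_n(z_0)>0$ for some $z_0\in B$. The function $u_n-\frac12|z-z_0|^2$ is subharmonic in $D(z_0;\rho)\cap\{u_n>0\}$, positive at $z_0$, and nonpositive where $u_n=0$. By the maximum principle, $u_n\ge\rho^2/2$ somewhere on $\partial D(z_0;\rho)$. This contradicts (i). So $u_n=0$ on $B$. There $\Lap\phi_n=\Lap Q(\zeta)/\Lap Q(p_n)\ge\frac12$, which also shows that $B\subset S_n$.

(iii) This follows from (i) and (ii), since $e^{-W_n}$ equals $e^{-\phi_n-\param_nu_n}$, or $e^{-\phi_n}\1_{S_n}$ if $\param_n=\infty$.
\end{proof}

\subsection{The model space}
For $t\in2I$ put
$$m(t)=2\int_\R e^{2tx-W(x)}\,dx=\sqrt{2\pi}\,e^{t^2/2}\,\Phi_{\param,I}(t).$$
If $a_\pm$ is finite, then $\phi(x)=4a_\pm x-2a_\pm^2$ beyond that endpoint. It follows that $m$ is finite and continuous on $2I$, even when $\param=0$. Also, $\Phi_{\param,I}\ge\Phi_{\infty,I}$, which is bounded below by a positive constant on $2I$. Hence
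$$k(z,w)=\int_{2I}e^{t(z+\bar w)}\,\frac{dt}{m(t)}$$
is entire in $z$ and $\bar w$. Completing the square, we find
\begin{equation}\label{kK}
k(z,w)e^{-W(z)/2-W(w)/2}=K_{\param,I}(z,w)\,e^{i(\im z^2-\im w^2)/2}.
\end{equation}

For $g\in L^2(2I,m\,dt)$, let $f_g(z)=\int_{2I}e^{tz}g(t)\,dt$. Plancherel's theorem on vertical lines and the Cauchy--Schwarz inequality give
\begin{equation}\label{planch}
\|f_g\|_W^2=\int_{2I}|g|^2m\,dt,\qquad |f_g(z)|^2\le k(z,z)\,\|f_g\|_W^2.
\end{equation}
The inequality is sharp, so by density
\begin{equation}\label{dense}
k(z,z)=\sup\{|f_g(z)|^2:\ g\in C_c^\infty(2I),\ \|f_g\|_W=1\}.
\end{equation}
The case $\param=0$ of \eqref{planch} shows that $\|f_g\|_\phi<\infty$ for all $g\in C_c^\infty(2I)$.

\section{Structure of limiting correlation kernels}\label{sec:up}

We first recall why growth on vertical lines restricts the spectrum.

\begin{lem}\label{spec}
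Let $f$ be entire with $\|f\|_W\le1$. Suppose that $N(x)=\int_\R|f(x+iy)|^2dy$ is locally bounded, and that $N(x)\le C(1+|x|)e^{\phi(x)}$ for $x\notin I$. Then $|f(z)|^2\le k(z,z)$ for all $z$.
\end{lem}

\begin{proof}
By the Paley--Wiener theorem for strips \cite[Chapter I]{PW}, local boundedness of $N$ implies that there is a function $g$ with
$$f(z)=\int_\R e^{tz}g(t)\,dt,\qquad N(x)=2\pi\int_\R e^{2tx}|g(t)|^2\,dt.$$
If $a_+<\infty$, then $N(x)=O(xe^{4a_+x})$ as $x\to+\infty$, so $g=0$ almost everywhere on $(2a_+,\infty)$. In the same way $g=0$ on $(-\infty,2a_-)$. Now apply \eqref{planch}.
\end{proof}

In the rest of this section, $Q$ is $C^2$-smooth near $S$.

\begin{lem}\label{bochner}
If $\deg q\le n-1$ and $v=|q|e^{-n\eqpot/2}$, then
$$\int_\C|\nabla v|^2\,dA=n\int v^2\,d\sigma.$$
Consequently there is a constant $M$, independent of $n$ and $\param_n$, such that
\begin{equation}\label{dirichlet}
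\int_\C\big|\nabla\big(|f|e^{-\phi_n/2}\big)\big|^2\,dA\le M\|f\|_{W_n}^2,\qquad f\in\calH_n.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{obst}, $\eqpot\in C^1\cap W^{2,2}_{\loc}$ on all of $\C$. Direct differentiation gives, almost everywhere,
$$|\nabla v|^2=|q'-nq\,\partial\eqpot|^2e^{-n\eqpot},\qquad \Lap(v^2)=|\nabla v|^2-nv^2\Lap\eqpot.$$
Integrate the second identity against $\chi_R$. Since $v^2=O(|\zeta|^{-2})$ at infinity, $\int v^2\Lap\chi_R\,dA\to0$ as $R\to\infty$, and the first claim follows.

We have $\eqpot=Q^{(\param_n)}$ on $S$, so $\int v^2d\sigma\le(\max_S\Lap Q)\|q\|^2_{nQ^{(\param_n)}}$. After rescaling, this is \eqref{dirichlet} with the constant $\max_S\Lap Q/\Lap Q(p_n)$, which is bounded in $n$.
\end{proof}

\begin{lem}\label{upper}
Under the hypotheses of Theorem \ref{main}, the functions $k_n(z,z)$ are locally uniformly bounded, and $\limsup_n k_n(z,z)\le k(z,z)$.
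\end{lem}

\begin{proof}
Let $f_n\in\calH_n$ with $\|f_n\|_{W_n}\le1$, and put $v_n=|f_n|e^{-\phi_n/2}$. A fixed disc $B\Subset\Omega_I$ lies in $S_n$ for large $n$, so $\int_Bv_n^2\,dA\le1$. By \eqref{dirichlet} and Poincar\'e's inequality, $(v_n)$ is bounded in $L^2_{\loc}(\C)$. Thus $(f_n)$ is a normal family.

Let $f$ be a subsequential limit, and put $v=|f|e^{-\phi/2}$. Fatou's lemma and weak lower semicontinuity give
$$\|f\|_W\le1,\qquad\int_\C|\nabla v|^2\,dA\le M.$$
Since $W=\phi$ on $\Omega_I$, there is $x_0\in I$ with $\int v(x_0+iy)^2dy<\infty$. For every $x$,
$$v(x+iy)^2\le2v(x_0+iy)^2+2|x-x_0|\int_\R|\nabla v(s+iy)|^2\,ds.$$
Integrating in $y$, we get $\int|f(x+iy)|^2dy\le C(1+|x|)e^{\phi(x)}$ for all $x$. By Lemma \ref{spec}, $|f(z)|^2\le k(z,z)$. Both assertions now follow from \eqref{extr}.
\end{proof}

\section{Approximation by polynomials}\label{sec:low}

We use H\"ormander's theorem \cite[Section 4.2]{H} in the following form, which results from the case $L=1$ by dilation. If $\psi_0$ is subharmonic on $\C$, $L>0$ and $F\in C_c^\infty(\C)$, then $\dbar s=F$ has a solution with
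\begin{equation}\label{horm}
\int_\C\frac{|s|^2e^{-\psi_0}}{L^2+|z|^2}\,dA\le\frac1{L^2}\int_\C|F|^2e^{-\psi_0}(L^2+|z|^2)\,dA.
\end{equation}

The point of the next lemma is that its constant depends on neither $L$ nor $\psi$, although $\psi$ may be harmonic on almost all of the annulus where the cut-off takes place.

\begin{lem}\label{ext}
For each bounded open interval $I'$ there are constants $C$ and $L_0$ with the following property. Let $L\ge L_0$, and let $\psi$ be a continuous subharmonic function on $\C$ with $\Lap\psi\ge\frac12$ on the rectangle $\Pi=\{x\in I',\ |y|<L\}$. Then for every entire $f$ there is a function $s$ such that $\chi_Lf-s$ is entire and
$$\|s\|_\psi^2\le C\int_{L<|z|<2L}|f|^2e^{-\psi}\,dA.$$
\end{lem}

\begin{proof}
Let $\mu$ be the uniform probability measure on $\Pi$, and put
$$P(z)=\int\log|z-w|^2\,d\mu(w).$$
Then $\Lap P=\pi\1_\Pi/(2L|I'|)$. Choose $L_0$ so large that this is at most $\frac12$ and $\Pi\subset D_{2L}$. The function $\psi_0=\psi-P$ is then subharmonic. We claim that
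\begin{equation}\label{Pbound}
\big|P(z)-\log(L^2+|z|^2)\big|\le C
\end{equation}
with an absolute constant. The upper bound for $P$ is clear, and so is the lower bound when $|z|\ge4L$. For the remaining $z$, the inequality $|z-w|\ge|\im(z-w)|$ gives
$$P(z)\ge\frac1{2L}\int_{-L}^L\log|y-t|^2\,dt\ge\log L^2-2.$$
This proves \eqref{Pbound}.

Thus $e^{-\psi_0}$ is comparable to $(L^2+|z|^2)e^{-\psi}$. Applying \eqref{horm} with $F=f\,\dbar\chi_L$, we obtain
$$\|s\|_\psi^2\le\frac C{L^2}\int_\C|f|^2|\dbar\chi_L|^2(L^2+|z|^2)^2e^{-\psi}\,dA.$$
It remains to note that $\dbar\chi_L$ is $O(1/L)$ and vanishes outside $L<|z|<2L$.
\end{proof}

\begin{lem}\label{lower}
Under the hypotheses of Lemma \ref{weights}, we have $\liminf_nk_n(z,z)\ge k(z,z)$ for all $z$.
\end{lem}

\begin{proof}
Fix $z_0$, and let $f=f_g$ with $g\in C_c^\infty(2I)$ and $\|f\|_W=1$. Since $\|f\|_\phi<\infty$,
$$\eps(L)^2:=\int_{|z|>L}|f|^2e^{-\phi}\,dA\to0\qquad(L\to\infty).$$
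Fix an interval $I'\Subset I$ and $L>\max\{L_0,|z_0|+1\}$. By Lemma \ref{weights}(ii), Lemma \ref{ext} applies to $\psi=\phi_n$ for large $n$. It gives entire functions $f_n=\chi_Lf-s_n$ with
$$\limsup_n\|s_n\|_{\phi_n}\le C\eps(L).$$
By \eqref{incl}, $f_n\in\calH_n$. Since $W_n\ge\phi_n$, Lemma \ref{weights}(iii) shows that
$$\limsup_n\|f_n\|_{W_n}\le1+C\eps(L).$$
The function $s_n$ is holomorphic in $D(z_0;1)$. The mean value inequality therefore gives $\limsup_n|s_n(z_0)|\le C'\eps(L)$, with $C'$ independent of $L$.

Insert $f_n$ in \eqref{extr}. Letting first $n\to\infty$ and then $L\to\infty$, we obtain $\liminf_nk_n(z_0,z_0)\ge|f(z_0)|^2$. Now use \eqref{dense}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{upper} and \ref{lower}, $k_n(z,z)\to k(z,z)$ locally boundedly. Since $|k_n(z,w)|^2\le k_n(z,z)k_n(w,w)$, the kernels form a normal family. A function which is entire in $z$ and $\bar w$ is determined by its values on the diagonal, so $k_n\to k$ locally uniformly on $\C^2$. Lemma \ref{weights}(iii) and \eqref{kK} finish the proof.
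\end{proof}

\begin{proof}[Proof of Corollary \ref{fixed}]
At a regular point, $S_n$ converges locally in measure to the left half plane. This gives (i).

In (ii), alternative (S) holds. Since $\sigma$ has no atoms, $p$ is not isolated in $S$, so $P$ vanishes on a line. After a rotation, which does not affect the claim, we have
$$u_n\to2x^2,\qquad\phi_n\to0,\qquad W_n\to2\param x^2$$
locally uniformly. Any sequence $f_n\in\calH_n$ with $\|f_n\|_{W_n}\le1$ is therefore normal. By \eqref{dirichlet}, each limit $f$ satisfies $\int|f'|^2dA=\int\big|\nabla|f|\big|^2dA<\infty$, so $f$ is constant. As $\int|f|^2e^{-2\param x^2}dA\le1$, the constant is zero. By \eqref{extr}, $k_n(z,z)\to0$ locally uniformly.
\end{proof}

\section{Potentials of low regularity}\label{sec:rough}

In this section we prove Theorem \ref{local}. We start with a pointwise estimate.

\begin{lem}\label{point}
Let $\param\le\param^*$, where $1\le\param^*<\infty$. Let $\deg q\le n-1$ and $\|q\|_{nQ^{(\param)}}\le1$, and put $F=|q|^2e^{-n\eqpot}$. For $\zeta\in S$ and small $t$, let $\mathfrak m(\zeta,t)$ be the mean of $Q-Q(\zeta)$ over $D(\zeta;t)$. Then
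$$F(\zeta)\le t^{-2}e^{n\param^*\mathfrak m(\zeta,t)},\qquad \sup_\C F=\sup_SF.$$
\end{lem}

\begin{proof}
The mean of $\eqpot$ over $D(\zeta;t)$ is at least $\eqpot(\zeta)=Q(\zeta)$. So the mean of $u$ is at most $\mathfrak m(\zeta,t)$, and the mean of $Q^{(\param)}\le Q+(\param^*-1)u$ is at most $Q(\zeta)+\param^*\mathfrak m(\zeta,t)$. Bound $\log|q(\zeta)|^2$ by its mean, and apply Jensen's inequality to $|q|^2e^{-nQ^{(\param)}}$. This gives the first estimate. The second is the maximum principle for $\log F$, which is subharmonic off $S$ and tends to $-\infty$ at infinity.
\end{proof}

Where $Q$ is $C^2$-smooth we have $\mathfrak m(\zeta,t)\le Ct^2$, and the choice $t=n^{-1/2}$ gives $F(\zeta)\le Cn$. In particular, if $Q$ is $C^2$-smooth near all of $S$, we recover the familiar bounds (cf.\ \cite[Section 3]{AKS})
\begin{equation}\label{BW}
F\le Cn\quad\text{and}\quad\bfR_n\le Cne^{-n\param u}\quad\text{on }\C.
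\end{equation}

\begin{proof}[Proof of Theorem \ref{local}: sufficiency]
Lemmas \ref{weights} and \ref{lower} use smoothness only near $p$. It therefore suffices to establish the conclusion of Lemma \ref{upper}.

Let $f_n\in\calH_n$ with $\|f_n\|_{W_n}\le1$. Let $q_n$ correspond to $f_n$ by \eqref{fq}, and put $F_n=|q_n|^2e^{-n\eqpot}$. Taking $t=e^{-\eps\sqrt n}$ in Lemma \ref{point}, we find
$$\log F_n\le2\eps\sqrt n+n\param^*\omega(e^{-\eps\sqrt n})=2\eps\sqrt n+o(\sqrt n).$$
As $\eps>0$ is arbitrary, $\log F_n\le\eps_n\sqrt n$ on $\C$ for some positive $\eps_n\to0$. Moreover, $F_n\le Cn$ on $S\cap D(p;\rho)$ for a small fixed $\rho$.

By (R), after decreasing $\rho$ we can find a Jordan domain $V\subset\C\setminus S$ with $C^{1,\beta}$ boundary which agrees with $\C\setminus S$ in $D(p;\rho)$. By the Kellogg--Warschawski theorem \cite[Section 3.3]{P}, a conformal map of $V$ onto the unit disc is Lipschitz. Hence the harmonic measure of $\partial V\setminus D(p;\rho)$ at $\zeta\in V$ is at most $C|\zeta-p|$. The two-constants theorem yields
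$$F_n(\zeta)\le Cn\exp\big(C\eps_n\sqrt n\,|\zeta-p|\big),\qquad\zeta\in D(p;\rho).$$
In rescaled form, $|f_n|^2e^{-\phi_n}\le Ce^{C\eps_n|z|}$ for $|z|<\rho/r_n$. Thus $(f_n)$ is normal, and each limit $f$ satisfies $|f|^2\le Ce^\phi$ and $\|f\|_W\le1$.

Since $\param<\infty$, $f$ is square integrable over every vertical strip of finite width. By the mean value inequality, the function $N(x)$ of Lemma \ref{spec} is locally bounded. In the right half plane $\phi=0$, so $f$ is bounded there and is the Poisson integral of its values on $i\R$. Hence $N(x)\le N(0)$ for $x\ge0$. Lemma \ref{spec} gives $|f(z)|^2\le k(z,z)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}: sharpness]
Let $\sigma$ be $\frac12\1_{D_1}dA$ plus half of the uniform probability measure on the circle $|\zeta|=e$. Up to a constant, its potential is
$$\eqpot(\zeta)=\begin{cases}\frac12|\zeta|^2,&|\zeta|\le1,\\ \frac12+\log|\zeta|,&1\le|\zeta|\le e,\\ 2\log|\zeta|-\frac12,&|\zeta|\ge e.\end{cases}$$
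Put $Q=\eqpot+u$, where $u\ge0$ is radial and continuous, vanishes exactly on the support of $\sigma$, and is locally Lipschitz off the circle $|\zeta|=e$. We choose $u$ so that
\begin{itemize}
\item $Q=\frac12|\zeta|^2$ for $|\zeta|\le2$;
\item $u=1/\log\big(1/\big||\zeta|-e\big|\big)$ near $|\zeta|=e$;
\item $u=|\zeta|^2$ for large $|\zeta|$.
\end{itemize}
Then $\sigma$ is the equilibrium measure of $Q$, by \cite[Theorem I.3.3]{ST}. The function $1/\log(1/t)$ is concave near $0$, so $\omega(t)=O(1/\log(1/t))$. We take $p=1$ and $\param=1$.

Let $j\le n/2+\sqrt n/4$. For $|\zeta|\ge2$ we have
$$|\zeta|^{2j}e^{-nQ}\le e^{-n/2}|\zeta|^{\sqrt n/2}e^{-nu}.$$
Near the circle $|\zeta|=e$ we have $|\zeta|\le3$, and $e^{-nu}\le e^{-\sqrt n}$ outside an annulus of width $2e^{-\sqrt n}$. Away from that circle, the integral of $|\zeta|^{\sqrt n/2}e^{-nu}$ over $|\zeta|\ge2$ is exponentially small in $n$. As $\frac12\log3<\frac23$, it follows that
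$$\|\zeta^j\|_{nQ}^2\le j!\,(2/n)^{j+1}+Ce^{-n/2-\sqrt n/3}.$$
The first term is at least $(2/n)e^{-n/2}$, so the second is negligible, uniformly in $j$. The monomials are orthogonal, and the central limit theorem for the Poisson distribution gives
$$R_n(0)\ge(1-o(1))\sum_{j\le n/2+\sqrt n/4}e^{-n/2}\frac{(n/2)^j}{j!}\to\varphi(-\sqrt2/4)>\frac12.$$
Since $R^{(1)}(0)=\frac12$, universality fails.
\end{proof}

\section{Scaling limit of the maximal distance}\label{sec:max}

We now assume the hypotheses of Theorem \ref{gumbel}. By (R) and compactness, after decreasing $\alpha\le1$, the set $\Gamma$ is a finite union of disjoint $C^{1,\alpha}$ Jordan curves, with $S$ on one side and $U$ on the other. Let $\nu(p)$ be the unit normal at $p\in\Gamma$ pointing into $U$. We take $I=(-\infty,0)$, so that
$$\phi=2x_-^2,\qquad W=2x_-^2+2\param x_+^2,\qquad m(0):=2\int_\R e^{-W}dx=\sqrt{2\pi}\,\Phi_\param(0).$$
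Since $\param>0$, the function $m$ is continuous at $0$.

\begin{lem}\label{rate}
There is $\beta>0$ such that, uniformly for $p\in\Gamma$,
$$u(p+\nu(p)\zeta)=2\Lap Q(p)(\re\zeta)_+^2+O(|\zeta|^{2+\beta}),\qquad\zeta\to0.$$
\end{lem}

\begin{proof}
For small $r$, put $u^r(z)=u(p+\nu(p)rz)/(r^2\Lap Q(p))$. On $D_4$, the Laplacian of $u^r-2x_+^2$ is bounded, and it is $O(r^\alpha)$ outside a strip $|x|\le Cr^\alpha$. Its $L^2$ norm is thus $O(r^{\alpha/2})$.

As in Lemma \ref{weights}, write $u^r-2x_+^2=g+H$, where $g=O(r^{\alpha/2})$ and $H$ is harmonic and bounded below in $D_4$. On $D(-1;\frac12)$ we have $u^r=0$, so $H=O(r^{\alpha/2})$ there. By Harnack's inequality, $H$ is uniformly bounded on compact subsets of $D_4$. Apply the three circles theorem to $\partial H$, with center $-1$ and radii $\frac14$, $2$, $\frac52$. It follows that $H=O(r^\beta)$ on $D(-1;2)\supset D_1$ for some $\beta\in(0,\alpha/2]$.
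\end{proof}

Take arbitrary points $p_n\in\Gamma$, and rescale by \eqref{resc} with $\nu_n=\nu(p_n)$. The error in \eqref{taylor} is now $O(r_n^\alpha|z|^{2+\alpha})$. Together with Lemma \ref{rate}, this gives
\begin{equation}\label{meso}
\phi_n-\phi\to0,\quad W_n-W\to0\qquad\text{uniformly for }|z|\le(\log n)^9.
\end{equation}
For large $n$, the part of this disc where $x\le-1$ lies in $S_n$, and $\Lap\phi_n\ge\frac12$ there.

\begin{lem}\label{tail}
Let $\xi=\xi_n\to+\infty$ with $\xi_n\le(\log n)^2$. Then
\begin{equation}\label{szego}
\xi\,k_n(\xi,\xi)\to\frac1{2m(0)}.
\end{equation}
Moreover, uniformly for $f\in\calH_n$ with $\|f\|_{W_n}\le1$,
\begin{equation}\label{locmass}
\xi|f(\xi)|^2\le C\int_{|z|<2\xi^4}|f|^2e^{-W_n}\,dA+o(1).
\end{equation}
\end{lem}

\begin{proof}
\textit{Upper bound.} Let $\|f\|_{W_n}\le1$, fix $T>0$, and let $|s|\le T$. By \eqref{BW} and \eqref{meso}, $|f|\le C_T$ on the half-disc $\{|z-s|\le\xi^4,\ \re z\ge s\}$. The function
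$$\theta(z)=\frac{\xi+\xi^2}{z+\xi^2}$$
equals $1$ at $\xi$. Its modulus is at most $1+o(1)$ on the half-disc, and is $O(\xi^{-2})$ on the circular part of the boundary. Cauchy's formula for $f\theta$ gives
$$|f(\xi)|\le\frac{1+o(1)}{2\pi}\int_{|y|<\xi^4}\frac{|f(s+iy)|}{|s+iy-\xi|}\,dy+O(\xi^{-2}).$$
Since $\int_\R|s+iy-\xi|^{-2}dy=\pi/(\xi-s)$, the Cauchy--Schwarz inequality yields
$$\xi|f(\xi)|^2\le\frac{1+o(1)}{4\pi}\int_{|y|<\xi^4}|f(s+iy)|^2\,dy+o(1).$$
Multiply by $4e^{-W(s)}$ and integrate over $|s|\le T$. By \eqref{meso},
$$4\xi|f(\xi)|^2\int_{-T}^Te^{-W(s)}ds\le(1+o(1))\int_{|z|<2\xi^4}|f|^2e^{-W_n}\,dA+o(1).$$
The choice $T=1$ gives \eqref{locmass}. Letting $T\to\infty$ after $n\to\infty$ gives the upper bound in \eqref{szego}.

\textit{Lower bound.} Fix $g\in C_c^\infty((-\infty,0))$ with $\int|g|^2=1$, and put $f(z)=\xi^{-1/2}f_g(z/\xi)$. By \eqref{planch},
$$\|f\|_W^2=\int|g(t)|^2m(t/\xi)\,dt\to m(0).$$
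Integration by parts shows that $|f_g(z)|\le C(1+|z|)^{-3}e^{Cx_-}$. Therefore $|f|^2e^{-\phi}\le C(1+|z|/\xi)^{-6}$, and
$$\int_{|z|>\xi^2}|f|^2e^{-\phi}\,dA=O(\xi^{-2}).$$
Apply Lemma \ref{ext} with $\psi=\phi_n$, $I'=(-2,-1)$ and $L=\xi^2$. By \eqref{incl} and \eqref{meso}, we obtain $f_n=\chi_Lf-s_n\in\calH_n$ with $\|s_n\|_{\phi_n}=O(\xi^{-1})$. As $s_n$ is holomorphic in $D(\xi;1)$, also $s_n(\xi)=O(\xi^{-1})$. Thus
$$\limsup_n\|f_n\|_{W_n}^2\le m(0),\qquad\xi|f_n(\xi)|^2\to\Big|\int e^tg(t)\,dt\Big|^2.$$
The supremum of the last expression over all such $g$ is $\int_{-\infty}^0e^{2t}dt=\frac12$. This proves \eqref{szego}.
\end{proof}

Fix $y\in\R$. Define $\ell_n>0$ by $2\param n\kappa\ell_n^2=t_n+y$, and put $\delta_n=n^{-1/2}\log n$. Let
$$E_n=\{\zeta\in U:\ \ell_n<d(\zeta)\le\delta_n\}.$$
Choose measurably a point $\zeta^*\in\Gamma$ nearest to $\zeta\in E_n$. Then $\zeta=\zeta^*+d(\zeta)\nu(\zeta^*)$. We apply Lemma \ref{tail} and \eqref{meso} with $p_n=\zeta^*$ and $\xi=d(\zeta)\sqrt{n\Lap Q(\zeta^*)}$. Since the sequences there were arbitrary, we have uniformly on $E_n$
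\begin{equation}\label{Rtail}
\bfR_n(\zeta)=(1+o(1))\,\frac{\sqrt{n\Lap Q(\zeta^*)}}{2m(0)\,d(\zeta)}\,e^{-2\param n\Lap Q(\zeta^*)d(\zeta)^2}.
\end{equation}

\begin{lem}\label{mean}
As $n\to\infty$,
$$\int_{E_n}\bfR_n\,dA\to e^{-y},\qquad\int_{U\cap\{d>\delta_n\}}\bfR_n\,dA\to0.$$
\end{lem}

\begin{proof}
By Lemma \ref{rate}, $u\ge\kappa d^2$ in $U$ near $\Gamma$. Since $u$ is positive and lower semicontinuous in $U$, there is $\eps>0$ such that $u\ge\eps\min\{d^2,1\}$ in $U$. By the growth assumption we may also suppose that $u\ge\eps\log|\zeta|$ for large $\zeta$. The second assertion now follows from \eqref{BW}.

Divide $\Gamma$ into arcs $J$ of length comparable to $n^{-1/4}$. Near such an arc, in suitable coordinates, $\Gamma$ is a graph with slope $O(n^{-\alpha/4})$. For nearby $\zeta\in U$ with $d(\zeta)\le\delta_n$, the height of $\zeta$ above the graph is $(1+O(n^{-\alpha/4}))d(\zeta)$. The abscissas of $\zeta$ and of a nearest point $\zeta^*$ differ by at most $\delta_n$. Hence, for $0<\ell\le\delta_n$,
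\begin{equation}\label{area}
\int_{\{\zeta\in U:\ \zeta^*\in J,\ d(\zeta)\le\ell\}}dA=2\ell\,\big(1+O(n^{-\alpha/5})\big)\int_Jds.
\end{equation}
On $J$ the function $\Lap Q$ varies by $O(n^{-\alpha/4})$. In \eqref{Rtail} we may thus replace $\Lap Q(\zeta^*)$ by $\Lap Q(p)$ for any $p\in J$.

Put $a=2\param n\Lap Q(p)$ and $\Psi(\ell)=e^{-a\ell^2}/\ell$. The function $\Psi$ is decreasing, so integration by parts and \eqref{area} give
$$\int_{E_n\cap\{\zeta^*\in J\}}\Psi(d)\,dA=2\Big(\int_{\ell_n}^{\delta_n}\Psi(\ell)\,d\ell+O\big(n^{-\alpha/5}\delta_n\Psi(\ell_n)\big)\Big)\int_Jds.$$
The integral over $(\ell_n,\delta_n)$ is $(1+o(1))\Psi(\ell_n)/(2a\ell_n)$. The error term is negligible in comparison, because $a\ell_n\delta_n=O(\log^{3/2}n)$. Summing over $J$, we obtain
$$\int_{E_n}\bfR_n\,dA=(1+o(1))\,\frac{\sqrt{n\kappa}}{2t_n\,m(0)}\int_\Gamma\sqrt{\frac\kappa{\Lap Q}}\;e^{-(t_n+y)\Lap Q/\kappa}\,ds.$$
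As $t_n\to\infty$, the probability measure proportional to $e^{-t_n\Lap Q/\kappa}ds$ concentrates where $\Lap Q$ is close to $\kappa$. By \eqref{tn}, the right side is therefore $(1+o(1))e^{-y}\log n/(2t_n)$, which tends to $e^{-y}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gumbel}]
By Lemma \ref{mean}, it suffices to count the particles in $E_n$. Their number is distributed as a sum of independent Bernoulli variables, whose parameters are the eigenvalues of the kernel $\bfK_n$ restricted to $E_n$; see \cite[Theorem 4.5.3]{HKPV}. The sum of the parameters is $\int_{E_n}\bfR_n\,dA\to e^{-y}$. The Poisson limit follows once we show that the largest one,
$$\Lambda_n=\sup\Big\{\int_{E_n}|q|^2e^{-nQ^{(\param)}}dA:\ \deg q\le n-1,\ \|q\|_{nQ^{(\param)}}=1\Big\},$$
tends to zero.

For such $q$ and for $\zeta\in E_n$, \eqref{szego} and \eqref{locmass} give
$$|q(\zeta)|^2e^{-nQ^{(\param)}(\zeta)}\le\bfR_n(\zeta)\Big(C\int_{D(\zeta;n^{-1/3})}|q|^2e^{-nQ^{(\param)}}dA+o(1)\Big),$$
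uniformly in $q$ and $\zeta$. Integrating over $E_n$ and using Fubini's theorem, we get
$$\Lambda_n\le Cn^{-2/3}\sup_{E_n}\bfR_n+o(1).$$
By \eqref{Rtail}, $\sup_{E_n}\bfR_n\le Cne^{-t_n}=n^{1/2+o(1)}$. Hence $\Lambda_n\to0$.
\end{proof}

\section{Summary and outlook}

The universality question of \cite{AKS} has an affirmative answer for the whole scale of confinements, and the Gumbel law found there does not depend on symmetry. The lower bound for the kernel is local, apart from the subharmonicity and growth of $\eqpot$. The upper bound needs some control of $Q$ on the rest of the droplet, and Theorem \ref{local} shows how much when $\param<\infty$.

We have not treated points where $\Lap Q=0$, limiting shapes other than strips, half planes and the whole plane, or rates of convergence. The value $\param=\infty$ is not covered by Corollary \ref{fixed}(ii) or by Theorem \ref{local}. All of our arguments use the determinantal structure, and they give no information about other temperatures.

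\end{document}
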